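\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FM}{\mathbf{M}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
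\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Large data for weakly collisional Landau equations]{Global smooth solutions with large data for the weakly collisional Landau and Vlasov-Poisson-Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global smooth solutions far from equilibrium are constructed on the torus for the Landau equation and the Vlasov-Poisson-Landau system with Coulomb collisions of small frequency. If the field is weak or absent, the positive Gevrey-3 datum may have arbitrary size and arbitrary spatial variation. For a field of any strength, it may be a small perturbation of any large homogeneous solution that remains Penrose stable. In both cases Landau damping holds uniformly in the collision frequency, the spatial average follows the homogeneous Landau equation for all time, and the solution tends to a Maxwellian. The proof is carried out in a Chemin-Lerner type space built on the Galilean vector fields.
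\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spatially homogeneous Landau equation with Coulomb interaction has global smooth solutions for large data, by the theorem of Guillen-Silvestre \cite{GS}. Much less is known when the distribution depends on the position. On the torus, large data are known to give local solutions \cite{HST}, while the global theory concerns small perturbations of a Maxwellian, without \cite{CM,Guo02} or with \cite{BZZ,CLN,Guo12} the self-consistent field. In the absence of collisions, on the other hand, Maxwellians play no special role, since the damping theorem of Mouhot-Villani \cite{MV} holds near general Penrose stable equilibria. This leads to two questions. Does a general smooth datum on the torus generate a global smooth solution if the interactions are weak enough? Does Landau damping near a non-Maxwellian state survive the collisions, which change that state by an amount of order one? This paper answers both questions affirmatively in a Gevrey-3 class with Gaussian tails, the second one under the condition that the state stays stable while it relaxes. The functional setting is adapted from the Chemin-Lerner type spaces that Duan-Liu-Xu \cite{DLX} introduced for the Boltzmann equation.

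The unknown $F=F(t,x,v)\geq0$ depends on $t\geq 0$, $v\in\R^3$ and $x\in\T^3=(\R/2\pi\Z)^3$. The torus carries its probability measure, and we write $\bar h=\int h\,dx$ and $h_{\neq}=h-\bar h$. The system is
\begin{equation}\label{VPL}
\begin{gathered}
\pa_tF+v\cdot\na_xF+E\cdot\na_vF=\nu Q(F,F),\qquad F(0)=F_0,\\
E=-\na_x\phi,\qquad -\Delta_x\phi=\theta\rho,\qquad \bar\phi=0,\qquad \rho=\int_{\R^3}F_{\neq}\,dv .
\end{gathered}
\end{equation}
Here $\nu>0$ is the collision frequency. The coupling constant $\theta$ is positive for a plasma, negative for gravitation, and zero for the Landau equation itself. The collision operator is
$$
Q(F,H)=\na_v\cdot\{(\Phi*F)\na_vH-(\Phi*\na_vF)H\},\qquad \Phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
$$

For $q>1/4$ and $B\geq1$, let $\mathfrak G(q,B)$ be the set of all $F_0\geq0$ such that
$$
\|e^{q|v|^2}\pa_{x,v}^\al F_0\|_{L^2_{x,v}}\leq B^{|\al|+1}(|\al|!)^3\ \text{ for all }\al,\qquad F_0\geq 1/B\ \text{ for }|v|\leq2 .
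$$
The number $B$ can be as large as we please. Fix $G_0=G_0(v)\in\mathfrak G(q,B)$ with the same mass, momentum and energy as $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Let $G(s,v)$ be the global solution of
$$
\pa_sG=Q(G,G),\qquad G(0)=G_0,
$$
and put $G(\infty)=\mu$ and $\widetilde G(s,\xi)=\int e^{-i\xi\cdot v}G\,dv$. We say that $(G_0,\theta_0)$ is \emph{stable} if the Penrose condition holds along this trajectory, that is,
\begin{equation}\label{Pen}
1+\theta_0\int_0^\infty e^{-zr}\,r\,\widetilde G(s,rk)\,dr\neq0
\end{equation}
for all $s\in[0,\infty]$, $k\in\Z^3\setminus\{0\}$ and ${\rm Re}\,z\geq0$. Every pair $(G_0,0)$ is stable. Given $F_0$, let $M(v)$ be the Maxwellian with the mass and momentum of $F_0$ and with $\int|v|^2M\,dv=\iint|v|^2F_0\,dxdv+\int\phi\rho\,dx|_{t=0}$. Let $\CS$ be the Schwartz class on $\T^3\times\R^3$.

\begin{theorem}\label{main}
Let $(G_0,\theta_0)$ be stable. There are $\eps_0,c,C>0$, depending only on $G_0,\theta_0,q,B$, with the following property. If $F_0\in\mathfrak G(q,B)$, $\nu>0$ and
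\begin{equation}\label{small}
\nu+|\theta-\theta_0|+\|\bar F_0-G_0\|_{L^1}+|\theta_0|\,\|F_0-\bar F_0\|_{L^1}\leq\eps_0,
\end{equation}
then \eqref{VPL} has a unique global solution with $M^{-1/2}F\in C([0,\infty);\CS)$. It is nonnegative, and for all $t\geq0$ and all $\al$,
\begin{gather}
\big\|M^{-1/2}\pa^\al_{x,v}\{F(t,x+tv,v)\}\big\|_{L^2}\leq C^{|\al|+1}(|\al|!)^3,\qquad
\|\rho(t)\|_{L^\infty}\leq Ce^{-ct^{1/3}},\label{res1}\\
\|F_{\neq}(t)\|_{L^\infty}\leq Ce^{-c(\nu^{1/3}t)^{1/9}},\qquad
\|F(t)-M\|_{L^\infty}\leq Ce^{-c(\nu t)^{1/9}}.\label{res2}
\end{gather}
Moreover, $\sup_{t\geq0}\|\bar F(t)-G(\nu t)\|_{L^\infty}$ tends to zero with the left side of \eqref{small}.
\end{theorem}

The two questions above correspond to $\theta_0=0$ and $\theta_0\neq0$.

\begin{corollary}\label{cor1}
Let $F_0\in\mathfrak G(q,B)$ have the mass, momentum and kinetic energy of $\mu$. The conclusions of Theorem \ref{main} hold with $G_0=\bar F_0$ whenever $\nu+|\theta|$ is small enough. In particular, for any fixed $\nu>0$ and $\theta\in\R$, the datum $\delta F_0$ generates a global smooth solution of \eqref{VPL} for all small $\delta>0$.
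\end{corollary}

\begin{corollary}\label{cor2}
Let $G_0$ be positive and radially symmetric, and let $\theta>0$ be arbitrary. The conclusions of Theorem \ref{main} hold for $F_0\in\mathfrak G(q,B)$ whenever $\nu+\|F_0-G_0\|_{L^1}$ is small enough.
\end{corollary}

Some comments are in order. In Corollary \ref{cor1} the datum need not be close to a Maxwellian or to any homogeneous function. As far as we know, this is new already for the Landau equation, $\theta=0$. No relation is imposed between $\nu$ and the other small quantities in \eqref{small}. The normalization of the moments is a choice of units, and $q>1/4$ means that the tails are lighter than $\sqrt\mu$, as in the usual perturbative theory. We stress that the admissible $\nu$ depends on the datum. Global regularity for arbitrary data at fixed $\nu$ is not addressed here.

Let us compare with earlier work. For hard spheres without a field, global solutions near large homogeneous ones were obtained by Arkeryd-Esposito-Pulvirenti \cite{AEP} and Gualdani-Mischler-Mouhot \cite{GMM}. Near vacuum in the whole space, Luk \cite{Luk} treated the Landau equation with moderately soft potentials by means of dispersion. On the torus the mass cannot disperse, so the nonlinearity eventually reshapes the solution, however small the datum is.

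For $\nu=0$, the theorem of \cite{MV} was extended to Gevrey indices below $3$ in \cite{BMM,GNR}, and to the critical index $3$ by Ionescu-Pausader-Wang-Widmayer \cite{IPWW}; see \cite{Luo} for echo cascades at this threshold. For small $\nu>0$, Chaturvedi-Luk-Nguyen \cite{CLN} proved Landau damping and enhanced dissipation for Sobolev perturbations of $\mu$ of size $\nu^{1/3}$, and the sharpness of that size is studied in \cite{ZZ}. The closest result to ours is due to Bedrossian-Zhao-Zi \cite{BZZ}. It covers perturbations of $\mu$ which are small, independently of $\nu$, in a Gevrey class of index below $2$. Theorem \ref{main} removes the closeness to a Maxwellian, and it works at the index $3$ of the collisionless theory.

We now describe the proof. First, the idea of \cite{DLX}, which goes back to \cite{CL}, is to estimate each block of the solution in $L^2_{x,v}$, to take the time norms and the square root, and only then to sum in $\ell^1$. The nonlinear terms become convolutions of sequences. We follow this plan, with the $n$-th block formed by the derivatives of order $n$ along $\na_x$ and $\na_v+t\na_x$. These fields were used for \eqref{VPL} in \cite{CLN}, and to infinite order in \cite{BZZ}. Since the time norm is inside the sum, each block can carry its own time weight. Our weights are a discrete variant of those in \cite{IPWW}, with one more term for the collisions.

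Second, the coefficients of $Q$ are not small. However, $Q$ depends compactly on its first argument, so that after phase mixing it sees only $\bar F$. Under a bootstrap bound of any size, the coefficients are therefore close to known functions when $\nu$ is small. The bounds of finite order then hold with constants independent of the bootstrap bound.

Third, away from a Maxwellian the term $E\cdot\na_vG$ is not compensated by the field energy. The collisions must then enter the equation for the density with a small constant, although their effect at time $\nu^{-1/3}$ is of order one. We achieve this by testing the equation against damped plane waves whose amplitude solves the principal part of the adjoint equation. The interactive functional of \cite{DLX} is replaced by a ghost weight in the spirit of \cite{Al}, which gives a smoothing estimate of Kato's type \cite{Ka}.

Section 2 fixes the notation and the norms, and Section 3 treats the collision operator. The averaging argument occupies Section 4. The nonlinear terms and the macroscopic quantities are estimated in Sections 5 and 6, and these bounds are combined in Section 7. Sections 8 and 9 contain the local theory and the proofs of the main results. Two auxiliary lemmas are proved in the appendix.

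\section{Notations and function spaces}

Constants $c,C$, and those implicit in $\lesssim$, depend only on $G_0,\theta_0,q,B$ and on fixed numbers of derivatives. Constants $c_\la,C_\la$ may depend also on a parameter $\la\in(0,1]$. We put $\br z=(1+|z|^2)^{1/2}$ for vectors, $\br t=1+t$ for times, and $\bar n=n+1$ for integers. The norm of $L^2_v$ is $|\cdot|_2$, and that of $L^2_{x,v}$ or $L^2_x$ is $\|\cdot\|$. The Fourier transform is $\hat h$ in $x$, and $\tilde h$ in $(x,v)$. The dissipation norm is
$$
|h|_\si^2=\int\big(|\na_vh|_v^2+\br v^{-1}h^2\big)dv,\qquad\text{where }\ |e|_v^2=\br v^{-3}(|e|^2+|v\times e|^2).
$$
We write $\|h\|_\si$ for its $L^2_x$ norm and $\|\cdot\|_{\si'}$ for the dual norm, and we set
$$
\|h\|_{-i}=\|\mu^{1/4}h\|_{L^2_xH^{-i}_v},\qquad i=0,1,2.
$$
Note that $\|h\|_{-1}\lesssim\|h\|_{\si'}$. The $L^2(0,T)$ norm of $\|h\|_\si$ is written $\|h\|_{L^2_T(\si)}$, and likewise for the other norms.

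Let $\sm=\sqrt\mu$, $F=\sm u$ and $u=\sm+f$. Define $D=\na_v-v/2$ and
$$
\Ga(h_1,h_2)=\sm^{-1}Q(\sm h_1,\sm h_2),\qquad L_uh=-\Ga(u,h)-\Ga(h,\sm).
$$
Then \eqref{VPL} becomes
\begin{equation}\label{feq}
(\pa_t+v\cdot\na_x)f+E\cdot Du=\nu\Ga(u,u)=-\nu L_uf .
\end{equation}
The function $f$ will not be small. Let $\FP$ be the orthogonal projection in $L^2_v$ onto the span of $\sm$, $v\sm$ and $|v|^2\sm$. By \cite{Guo02}, $(L_\sm h,h)\geq c|h-\FP h|_\si^2$.

The six operators $Z=(\na_x,D+t\na_x)$ commute with each other, with $D$, and with $\pa_t+v\cdot\na_x$. Since $\sm Dh=\na_v(\sm h)$, they obey the Leibniz rule on $\Ga$. For $\al\in\mathbb N^6$ put
$$
h_\al=Z^\al h,\qquad [h]_n=\max_{|\al|=n}\|h_\al\|.
$$
On $\rho$ and $E$ the subscript $\al$ stands for $(\na_x,t\na_x)^\al$, so that $\rho_\al=\int\sm(f_\al)_{\neq}dv$.

\begin{lemma}\label{vf}
Let $h\in\CS$.

\noindent$(1)$ The sequence $[h]_n$ is nondecreasing and log-convex, and $[\sm]_n\leq\sqrt{n!}$. If $W$ is a product of $m$ components of $\na_x$, $v$ and $\na_v+t\na_x$, then $\|Wh\|\lesssim[h]_m$.

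\noindent$(2)$ We have $\sup_x|h|_2\lesssim[h]_2$, $\|h\|_{L^\infty}\lesssim[h]_4$ and $\|Dh\|+\|h\|_\si\lesssim[\bar h]_1+\br t[h_{\neq}]_1$.

\noindent$(3)$ For a fixed Schwartz function $\chi(v)$, we have $\|\int h_{\neq}\chi\,dv\|_{H^m_x}\lesssim\br t^{-m}[h]_{2m}$.
\end{lemma}

\begin{proof}
For $i\leq3$ we have $Z_i^*=-Z_i$. For $i,j\geq4$ we have $Z_i^*Z_j-Z_jZ_i^*=\delta_{ij}$ and $Z_i^*\sm=0$, hence $\|Z_ih\|^2=\|Z_i^*h\|^2+\|h\|^2$. This gives the monotonicity and the bound for $\sm$. It also gives $\|Z_ih\|^2=(h,Z_i^*Z_ih)\leq\|h\|\|Z_i^2h\|$, which implies log-convexity. The factors of $W$ are combinations of the $Z_i$ and $Z_i^*$. The bound for $W$ follows by induction, replacing the leftmost $Z_i^*$ by $Z_i$ and commuting it to the right. For (2), apply the Sobolev inequality to $h(x+tv,v)$ and write $\na_v=(\na_v+t\na_x)-t\na_x$. The same identity and integration by parts in $v$ give (3).
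\end{proof}

Below, ``interpolation'' refers to this log-convexity. We next define the weights. With $\varphi(r)=r^{1/6}/(1+r^{1/6})$, let
$$
\Psi_n(t)=\frac{\bar n}{30}\big\{\varphi(t)+\varphi(t/\bar n^2)+\varphi(t/\bar n^3)\big\},\quad \ga_n=\Psi_n',\quad
w_n(t)=\frac{\la^{(n-20)_+}}{(n!)^3}e^{-\Psi_n(t)} .
$$
We also put
$$
p_j=\frac{\bar j^2\la^j}{4^j(j!)^3},\qquad \Omega_n=\big\{(t,k):\ k\neq0,\ |k|\br t\leq14\,\bar n^3/\la\big\}.
$$

\begin{lemma}\label{wt}
The function $\ga_n$ is decreasing, and for $0\leq j\leq n$,
\begin{equation}\label{w1}
\ga_n\gtrsim\bar n\br t^{-2},\qquad \ga_n\lesssim\bar j^2\ga_{n-j},\qquad w_n\leq2\la^{-1}\bar n^3w_{n+1}.
\end{equation}
If $n\geq40$ and $1\leq j\leq n$, then $\binom njw_n\leq\la(j!)^{-3}w_{n-j}$. If also $j\leq n/2$, then
\begin{equation}\label{w2}
\bar j\binom njw_n\leq p_jw_{n-j},\qquad \binom njw_n\leq C_\la n\,p_jw_{n-j+1}.
\end{equation}
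For $j\geq1$ and $0\leq m\leq16$,
\begin{equation}\label{w3}
p_j\lesssim\la2^{-j}\inf_tw_{j+m}.
\end{equation}
Finally, for $(t,k)\in\Omega_n$ and $\tau\leq t$,
\begin{gather}
|k|^{1/2}\ga_n(t)^{-3}\leq C_\la\br t^2,\label{w4}\\
\br t\exp\big(-\br t\ga_n(t)/(6|k|)\big)\leq C_\la|k|^2,\label{w5}\\
\br t^2w_n(t)\leq C_\la\br\tau^2w_n(\tau).\label{w6}
\end{gather}
\end{lemma}

\begin{proof}
The function $\varphi$ is concave, and $r\varphi'=\varphi(1-\varphi)/6$ is comparable to $\min(r,1/r)^{1/6}$. Differentiating in $\bar n$ gives $0\leq\Psi_{n+1}-\Psi_n\leq1/10$. Also $\Psi_n\leq\bar n/10$ and $\bar n\leq\bar j(n-j+1)$. These facts imply \eqref{w1} and \eqref{w3}. Next,
$$
\binom nj\frac{w_n}{w_{n-j}}\leq\binom nj^{-2}\frac{\la^{\min(j,n-20)}}{(j!)^3},
$$
and $\binom nj\geq\frac nj2^{j-1}\geq2^j$ for $1\leq j\leq n/2$. This proves the binomial bounds.

Let $(t,k)\in\Omega_n$ and $U=\br t\ga_n(t)\geq\br t\ga_n(\br t)$. The third term of $\Psi_n$ gives $U\geq c_\la\bar n^{1/2}\br t^{1/6}\geq c_\la|k|^{1/6}\br t^{1/3}$, which is \eqref{w4}. With $z=\br t/\bar n^2$, the second term gives $U\gtrsim\bar n\min(z,1/z)^{1/6}$. Hence
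$$
\br t|k|^{-2}e^{-U/(6|k|)}\lesssim\br tU^{-2}e^{-U/(12|k|)}\lesssim z\max(z,1/z)^{1/3}e^{-U/(12|k|)}.
$$
This is bounded for $z\leq1$. For $z\geq1$ we have $|k|\leq C_\la\bar n/z$, so that $U/|k|\geq c_\la z^{5/6}$, and \eqref{w5} follows. The bound \eqref{w6} is clear if $t\leq2\br\tau$. Otherwise the first term gives $\Psi_n(t)-\Psi_n(\tau)\geq c\bar n\br\tau^{-1/6}$, and we use $\br t^2\leq C_\la\bar n^6$.
\end{proof}

\begin{definition}
For $T\geq0$ let
$$
\|\psi\|_{X_n}=\sup_{0\leq t\leq T}\|\psi\|+\sqrt\nu\,\|\psi\|_{L^2_T(\si)}+\|\sqrt{\ga_n}\,\psi\|_{L^2_TL^2}.
$$
The Chemin-Lerner type norm of $f$ is
$$
Y_T=\sum_{n\geq0}y_n,\qquad y_n=\max_{|\al|=n}\|w_nf_\al\|_{X_n}.
$$
\end{definition}

Whenever the Leibniz rule is applied we write $n=|\al|$ and $j=|\be|$, and we use $\sum_{|\be|=j}\binom\al\be=\binom nj$.

\section{Trilinear estimates}

For a function $h(v)$, let $|h|_\Ga$ be the best constant in
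$$
|(\Ga(h,h_1),h_2)|\leq|h|_\Ga|h_1|_\si|h_2|_\si .
$$
Fix three nonzero smooth functions $0\leq\chi_i(v)\leq1$, where $\chi_i$ is supported within distance $1/100$ of one half of the $i$-th coordinate vector.

\begin{lemma}\label{coll}
$(1)$ We have $|h|_\Ga\lesssim|\br v^8\sm h|_2\lesssim\min(|h|_2,|h|_\si)$. For $h\in\CS$,
\begin{equation}\label{mix}
\sup_x|h_{\neq}|_\Ga\lesssim\br t^{-1/9}[h]_3 .
\end{equation}

\noindent$(2)$ We have $|\mu^{1/4}\Ga(h_1,h_2)|_{H^{-2}_v}\lesssim|h_1|_2|h_2|_2$.

\noindent$(3)$ Suppose $F=\sm u\geq0$ and $\int F\chi_i\,dv\geq c_0>0$ for $i=1,2,3$. Then, with constants depending on $c_0$, we have $e\cdot(\Phi*F)e\geq c|e|_v^2$. Moreover both $-(\Ga(u,h),h)$ and $(L_uh,h)$ are bounded below by
$$
c|h|_\si^2-C\big(1+|\br v^{10}F|_{L^\infty_v}\big)|h|_2^2 .
$$

\noindent$(4)$ There is $c_1>0$ such that $(L_uh,h)\geq c|h|_\si^2-C|\FP h|_2^2$ whenever $|u-\sm|_\Ga\leq2c_1$.
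\end{lemma}

\begin{proof}
Let $H=\sm h$ and $b={\rm div}\,\Phi=-2z/|z|^3$. Then
\begin{equation}\label{weak}
(\Ga(h,h_1),h_2)=-\int(\na_v+v/2)h_2\cdot\{(\Phi*H)Dh_1-(b*H)h_1\}\,dv .
\end{equation}
Split $\Phi$ and $b$ smoothly into parts supported in $|z|\leq2\delta$ and in $|z|\geq\delta$, where $\delta\leq1$ and $z=v-v_*$. The near parts have norm $O(\delta^{1/2})$ in $L^2$ and $L^{6/5}$ respectively. Their convolutions with $H$, multiplied by $\br v^3$, are thus $O(\delta^{1/2}|\br v^3H|_2)$ in $L^\infty$ and $L^3$. For the second of them we use $|\br v^{-3/2}h_1|_{L^6}\lesssim|h_1|_\si$.

For the far parts, note that $e\cdot\Phi(z)e'=(z\times e)\cdot(z\times e')/|z|^3$ and $|z|^{-1}\lesssim\delta^{-1}\br{v_*}/\br v$. The far parts of $e\cdot\Phi e'$ and $e\cdot b$, and their gradients in $v_*$, are therefore bounded by $C\delta^{-4}\br{v_*}^5|e|_v|e'|_v$ and $C\delta^{-4}\br{v_*}^5\br v^{-1/2}|e|_v$ respectively. Altogether,
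$$
|h|_\Ga\lesssim\delta^{1/2}|\br v^8H|_2+\delta^{-4}|\br v^8H|_{H^{-1}_v}.
$$
The choice $\delta=1$ gives the first claim of (1). Writing $t\na_x=(\na_v+t\na_x)-\na_v$, we get $\br t\|\br v^8H_{\neq}\|_{H^2_xH^{-1}_v}\lesssim[h]_3$. Then $\delta=\br t^{-2/9}$ gives \eqref{mix}.

For (2), take $\chi\in H^2_v$ and put $\chi'=\mu^{-1/4}\chi$ and $H_i=\sm h_i$. Then
$$
(\mu^{1/4}\Ga(h_1,h_2),\chi)=\int H_2\{(\Phi*H_1):\na^2\chi'+2(b*H_1)\cdot\na\chi'\}dv .
$$
It remains to use $|\Phi*H_1|_{L^\infty}+|b*H_1|_{L^3}\lesssim|h_1|_2$ and $\chi,\na\chi\in L^6$.

For (3), let $|e|=1$. Then $e\cdot\Phi(v-v_*)e={\rm dist}(v_*,v+\R e)^2/|v-v_*|^3$. On the support of one of the $\chi_i$ this distance is at least $\max(1/4,|v\times e|-1)$, which proves the ellipticity. Since ${\rm div}\,(b*F)=-8\pi F$, formula \eqref{weak} gives
\begin{multline*}
-(\Ga(u,h),h)=\int\na h\cdot(\Phi*F)\na h\,dv\\
-\int\Big\{\tfrac14v\cdot(\Phi*F)v+\tfrac12v\cdot(b*F)+4\pi F\Big\}h^2dv .
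\end{multline*}
The bracket is $O(|\br v^{10}F|_{L^\infty})$, and $|(\Ga(h,\sm),h)|\lesssim|h|_2|h|_\si$. This proves (3). Part (4) follows from the coercivity of $L_\sm$.
\end{proof}

For $\al\neq0$ we have $Z^\al\Ga(u,u)=\Ga(u,f_\al)+\Ga(f_\al,u)+\CN_\al$, where
$$
\CN_\al=\sum_{0<\be\leq\al}\binom\al\be\{\Ga(\sm_\be,f_{\al-\be})+\Ga(f_{\al-\be},\sm_\be)\}+\sum_{0<\be<\al}\binom\al\be\Ga(f_\be,f_{\al-\be}).
$$
The next lemma is the counterpart of \cite[Lemma 3.1]{DLX}. Its small factor comes from $\la$ and not from the size of $f$.

\begin{lemma}\label{tri}
It holds that
$$
\sum_{n\geq40}\max_{|\al|=n}\Big\{\sqrt\nu\|w_n\CN_\al\|_{L^2_T(\si')}+\|\sqrt{\ga_n}w_n\CN_\al\|_{L^2_T(-2)}\Big\}\lesssim\la(1+Y_T)Y_T .
$$
\end{lemma}

\begin{proof}
By Lemmas \ref{wt} and \ref{coll}, the terms containing $\sm_\be$ with $|\be|=j$ contribute to the bracket at most $C\la\bar j(j!)^{-3}\sqrt{(j+1)!}\,y_{n-j}$. Each remaining term is $\Ga(f_\be,f_{\al-\be})$ or $\Ga(f_{\al-\be},f_\be)$ with $1\leq j\leq n/2$. In the norm $\|\cdot\|_{\si'}$ these are bounded by
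$$
C\sup_x|f_\be|_2\,\|f_{\al-\be}\|_\si\qquad\text{and}\qquad C\|f_{\al-\be}\|\sup_x|f_\be|_\si .
$$
In the norm $\|\cdot\|_{-2}$ both are bounded by $C\|f_{\al-\be}\|\sup_x|f_\be|_2$. By \eqref{w3} and the Sobolev inequality in $x$,
$$
p_j\Big\{\sup_{t,x}|f_\be|_2+\sqrt\nu\,\big\|\sup_x|f_\be|_\si\big\|_{L^2_T}\Big\}\lesssim\la2^{-j}Y_T .
$$
By \eqref{w1} and \eqref{w2}, these terms therefore contribute at most $C\la2^{-j}Y_Ty_{n-j}$. Summation over $j$ and $n$ finishes the proof.
\end{proof}

\section{Averaging and estimates of finite order}

Write $G(\nu t)=\sm u_G$ and $u_G=\sm+g$. The properties of $G$ that we need are collected in Lemma \ref{hom}. It is shown in Section 9 that, after enlarging $B$, we may assume $M=\mu$ and
\begin{equation}\label{data}
\begin{gathered}
{[f_0]_n}\leq B^{n+1}(n!)^3,\qquad F_0\geq1/B\ \text{ for }|v|\leq1,\\
\nu+|\theta-\theta_0|+\|\bar f_0-g(0)\|+\|\theta(f_0)_{\neq}\|\leq\eps .
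\end{gathered}
\end{equation}
The parameters $K\geq1$, $\la\leq\min\{1/K,1/(2B)\}$, $\ka\in(0,1]$ and $\eps$ will be chosen in this order. Note that $\sum_n\bar n^3w_n(0)[f_0]_n\leq C$. In Sections 4 to 7 we assume that
\begin{equation}\label{H}
f\in C([0,T];\CS)\ \text{ solves \eqref{feq}},\qquad F\geq0,\qquad Y_T\leq K,
\end{equation}
and that $\eps$ is small in terms of $\la$ and $\ka$. We write $o(1)$ for a quantity that tends to zero with $\eps$ for fixed $\la,\ka$, uniformly in $t\leq T$, in $T$ and in the data. It is essential that the constants $c,C$ do not depend on $K$, $\la$ or $\ka$.

From \eqref{H} we have
\begin{equation}\label{gev}
[f]_n\leq C_\la(n!)^3(e^{1/10}/\la)^n .
\end{equation}
Mass, momentum and $\iint|v|^2F+\int\phi\rho$ are conserved. Derivatives of $1,v,|v|^2$ are affine functions, so integration by parts gives
\begin{equation}\label{cons}
\FP\bar f_\al=0\quad(\al\neq0),\qquad |\FP\bar f|_2\lesssim\|\rho\|^2 .
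\end{equation}

\begin{lemma}\label{aver}
For each fixed $m$,
\begin{gather}
\|\rho\|_{L^\infty}\leq C_\la e^{-c_\la t^{1/3}},\label{damp}\\
\br t^m\|(\phi,\pa_t\phi)\|_{H^m}+[\bar f-g]_m=o(1).\label{close}
\end{gather}
Moreover, for all $(t,x)$, all $|\be|<40$ and $i=1,2,3$,
\begin{equation}\label{coef}
|u_\be|_\Ga\leq C,\qquad \int F\chi_i\,dv\geq c .
\end{equation}
\end{lemma}

\begin{proof}
We have $(c|k|\br t)^n|\hat\rho(t,k)|\leq[f]_n$. Optimizing in $n$ with \eqref{gev} gives \eqref{damp}.

Since $\Ga(u,u)=(\Phi*F):D^2u+8\pi Fu$, equation \eqref{feq} shows that
$$
\|(\pa_t+v\cdot\na_x)f\|\leq C_\la\br t^2(\nu+\|\theta f_{\neq}\|).
$$
By Gronwall's inequality and interpolation, for any fixed $t_1$ and $m$,
\begin{equation}\label{short}
[\theta f_{\neq}]_m+[f-f_0(x-tv,v)]_m=o(1)\qquad\text{for }t\leq t_1 .
\end{equation}
The continuity equation $\pa_t\rho=-\na_x\cdot\int v\sm f\,dv$ and Lemma \ref{vf}(3) bound the first term of \eqref{close} by $C\br t^{-1}[\theta f_{\neq}]_{2m+2}$. This is $o(1)$ for $t\leq t_1$ and at most $C_\la/t_1$ afterwards. As $t_1$ is arbitrary, that term is $o(1)$.

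The difference $\zeta=\bar f-g$ solves
$$
\pa_t\zeta+\nu L_{u_G}\zeta=\nu\Ga(\zeta,\bar f)+\nu\overline{\Ga(f_{\neq},f_{\neq})}-\overline{E\cdot Df}.
$$
By \eqref{coerG}, \eqref{cons} and \eqref{mix},
$$
\frac d{dt}|\zeta|_2^2\leq C\nu\big(\mathbf 1_{\nu t\leq s_0}+\|f\|_\si^2\big)|\zeta|_2^2+C_\la\nu\br t^{-2/9}\|f\|_\si^2+o(1)\br t^{-2}.
$$
The coefficient of $|\zeta|_2^2$ has integral at most $C_\la$. For the second term we use $\|f\|_\si\leq C_\la\br t$ when $t\leq\nu^{-1/4}$, and \eqref{H} afterwards. Its integral is at most $C_\la(\nu^{1/4}+\nu^{1/18})$. Thus $|\zeta|_2=o(1)$, and interpolation completes the proof of \eqref{close}.

Finally choose $t_1$ large in terms of $\la$. For $t\geq t_1$, the contribution of $f_{\neq}$ to both quantities in \eqref{coef} is as small as we wish, by \eqref{mix} and Lemma \ref{vf}(3). So \eqref{coef} follows from \eqref{close} and Lemma \ref{hom}. For $t\leq t_1$ it follows from \eqref{short} and \eqref{data}, because free transport preserves $[\,\cdot\,]_m$ and the lower bound on $|v|\leq1$.
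\end{proof}

We next deduce enhanced dissipation from mixing, a principle known for passive scalars, cf.~\cite{CDE}. Put $d(t)=(1+\nu^{1/3}t)^{-3}$.

\begin{lemma}\label{enh}
It holds that
\begin{gather}
\|f_{\neq}\|\leq C_\la\exp\big(-c_\la(\nu^{1/3}t)^{1/9}\big),\label{ed}\\
\sum_{j\geq0}p_j\sup_{t\leq T}\Big\{d(t)^{-1}[\theta f_{\neq}]_{j+16}+\br t^4\max_{|\be|=j}\|E_\be\|_{L^\infty}\Big\}=o(1).\label{low}
\end{gather}
\end{lemma}

\begin{proof}
Let $h=f_{\neq}$, so that $\Ga(u,u)=\Ga(u,h)+\Ga(h,\bar u)+\Ga(\bar u,\bar u)$. By Lemma \ref{coll} and \eqref{coef},
\begin{equation}\label{neq}
\frac d{dt}\|h\|^2+c\nu\|h\|_\si^2\leq C_\la\nu\|h\|^2+C_\la\br t\|E\| .
\end{equation}
Let $R\geq1$. At any time when $\|h\|\geq e^{-R}$, interpolation between the orders $0$ and $\lceil R\rceil$, followed by H\"older's inequality, gives
\begin{equation}\label{logint}
[h]_1\leq C_\la R^3\|h\|,\qquad \|\br v^{-a}h\|\geq c_\la R^{-3a}\|h\|\quad(a=\tfrac12,\tfrac32).
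\end{equation}
Fix $t_1\leq T$ with $\Upsilon=\nu^{1/3}t_1\geq1$, and take $R=\Upsilon^{1/9}$. The Poincar\'e inequality and $t\na_x=(D+t\na_x)-D$ give $t\|\br v^{-3/2}h\|\lesssim[h]_1+\|h\|_\si$. At those times in $[t_1/2,t_1]$ when $\|h\|\geq e^{-R}$, we conclude that
$$
\|h\|_\si\geq\big(c_\la\nu^{-1/3}\Upsilon^{1/2}-C_\la\Upsilon^{1/3}\big)\|h\|.
$$
For small $\nu$, the function $z=(\|h\|^2-e^{-2R})_+$ therefore satisfies
$$
z'+c_\la\Upsilon^2t_1^{-1}z\leq C_\la e^{-c_\la t_1^{1/3}}\qquad\text{on }[t_1/2,t_1].
$$
Integration gives \eqref{ed} at time $t_1$.

We have $\|\theta h\|=o(1)$, by \eqref{neq} and \eqref{close} when $\nu t\leq1$ and by \eqref{ed} when $\nu t\geq1$. Using \eqref{ed} once more, $\|\theta h\|^{1/5}\leq o(1)d(t)$. For $i\geq1$ let $n=\lceil5i/4\rceil$. Since $(n!)^{1/n}/n$ decreases, $(n!)^{i/n}\leq i!\,(n/i)^i\leq e\,i!\,(5/4)^i$. Interpolation between the orders $0$ and $n$ gives, uniformly in $i$,
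$$
[\theta h]_i\leq o(1)\,d(t)\,(i!)^3(3/\la)^i .
$$
This proves the first half of \eqref{low}. Each term of the second half is $o(1)$ by \eqref{close}, and is at most $Cp_j\sup_t[f]_{j+6}\leq C_\la2^{-j}$. Hence their sum is $o(1)$.
\end{proof}

\begin{lemma}\label{fin}
There is $\fb(t)\geq0$ with $\int_0^T\fb\,dt\leq C$ such that, for all $(t,x)$ and all $h(v)$,
\begin{equation}\label{coer}
\nu(L_uh,h)\geq c\nu|h|_\si^2-C\nu|\FP h|_2^2-\fb|h|_2^2 .
\end{equation}
Furthermore,
\begin{equation}\label{finite}
\sum_{n<40}y_n+\nu\int_0^T\sup_x|f|_\si^2\,dt\leq C .
\end{equation}
\end{lemma}

\begin{proof}
For $\nu t\geq s_0$ we have $|f|_\Ga\leq c_1+o(1)$, by Lemma \ref{hom}, \eqref{close} and \eqref{mix}. Then Lemma \ref{coll}(4) applies, and we take $\fb=0$. For $\nu t\leq s_0$ we use Lemma \ref{coll}(3), together with
$$
\|\br v^{10}F\|_{L^\infty}\lesssim[\bar u]_4+[f_{\neq}]_4\leq C+C_\la d(t).
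$$
Since $\nu\int d\,dt=o(1)$, this proves \eqref{coer}.

Now let $n=|\al|<40$. Then
\begin{multline*}
(\pa_t+v\cdot\na_x+\nu L_u)f_\al\\
=\nu\sum_{0<\be\leq\al}\binom\al\be\{\Ga(u_\be,f_{\al-\be})+\Ga(f_{\al-\be},\sm_\be)\}-Z^\al(E\cdot Du).
\end{multline*}
By \eqref{cons} and Lemma \ref{vf}(3), $\|\FP f_\al\|\leq C_\la\br t^{-1}$. Hence \eqref{coer}, \eqref{coef} and \eqref{close} give
$$
\frac d{dt}\|f_\al\|^2+c\nu\|f_\al\|_\si^2\leq2\fb\|f_\al\|^2+C\nu\sum_{|\be|<n}\|f_\be\|_\si^2+o(1)\br t^{-2}.
$$
By induction on $n$, $\sup_t\|f_\al\|+\sqrt\nu\|f_\al\|_{L^2_T(\si)}\leq C$. Since $w_n\leq1$ and $\int\ga_n\,dt\leq\bar n/10$, we obtain \eqref{finite}.
\end{proof}

\section{Estimate on nonlinear term}

From now on $n=|\al|\geq40$. Applying $Z^\al$ to \eqref{feq}, we find
\begin{equation}\label{block}
\begin{gathered}
(\pa_t+v\cdot\na_x+E\cdot D+\nu L_u)f_\al-\nu\Ga(f_\al,f)=S_\al,\\
S_\al=\nu\CN_\al-E_\al\cdot Du_G-\CR_\al-\CT_\al .
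\end{gathered}
\end{equation}
The reaction and transport terms, in the terminology of \cite{BMM}, are
$$
\CR_\al=\sum_{\be\leq\al}\binom\al\be E_{\al-\be}\cdot Dh^\be,\qquad
\CT_\al=\sum_{1\leq|\be|\leq n/2}\binom\al\be E_\be\cdot Df_{\al-\be},
$$
where $h^0=f-g$ and $h^\be=\sm_\be+\mathbf 1_{|\be|<n/2}f_\be$ for $\be\neq0$.

Let $\eta$ denote any quantity of the form $K\la+C_\la\ka+o(1)$. By the order in which the parameters are chosen, $\eta$ can be made arbitrarily small, and we assume $\eta\leq1$. By Lemma \ref{wt}, \eqref{close} and \eqref{low}, there is a sequence $c(j)\geq0$ with $\sum_{j\geq0}c(j)\lesssim\eta$ such that
\begin{equation}\label{hb}
\binom njw_n[\bar h^\be]_{16}\leq c(j)w_{n-j},\qquad
\binom njw_n[\theta h^\be_{\neq}]_{16}\leq c(j)\,\ka\,d(t)\,w_{n-j}.
\end{equation}

A velocity derivative of $h_{\neq}^\be$ costs a factor $\br t$. We charge this factor to the density by setting
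$$
\Lambda(t)=|\theta|+\ka\br td(t),\quad M_n=\max_{|\al|=n}\big\|\Lambda w_n|\na_x|^{-1}\rho_\al\big\|_{L^2_TL^2},\quad \CM_T=\sum_{n\geq0}M_n .
$$
We also need a norm which is concentrated near the velocity frequencies $\xi=-tk'$. With $\omega=\br v^{-2}$, let
$$
\fp(t,k,\xi)=\sum_{k'\neq k}\br{k'}^{-6}\br{\xi+tk'}^{-4},\qquad
\|\psi\|_\fp^2=\frac1{(2\pi)^3}\sum_k\int\fp\,|\widetilde{\omega\psi}|^2d\xi .
$$
If $e(x)$ has mean zero, then Plancherel's theorem, the Cauchy-Schwarz inequality in $(k,k',\xi)$ and Lemma \ref{vf}(1) give
\begin{equation}\label{pair}
|(eh,\psi)|\lesssim\sum_{k\neq k'}|\hat e(k-k')|\int|\widetilde{\omega^{-1}h}(k',\xi)|\,|\widetilde{\omega\psi}(k,\xi)|\,d\xi\lesssim\|e\|\,[h]_7\|\psi\|_\fp .
\end{equation}
In particular $\|\FP\psi_{\neq}\|\lesssim\|\psi\|_\fp\lesssim\|\psi\|$. Put $\|\psi\|_{X_n^+}=\|\psi\|_{X_n}+\|\psi\|_{L^2_T(\fp)}$.

\begin{lemma}\label{src}
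There are numbers $\Sigma_n\geq 0$ with $\sum_{n\geq40}\Sigma_n\lesssim\CM_T+\eta Y_T$ such that, for all $\psi$,
$$
\int_0^T|(w_nS_\al,\psi)|\,dt\leq\Sigma_n\|\psi\|_{X_n^+}.
$$
\end{lemma}

\begin{proof}
The term $\nu\CN_\al$ is covered by Lemma \ref{tri}. By \eqref{pair}, the term $E_\al\cdot Du_G$ contributes $CM_n$ to $\Sigma_n$. By Lemma \ref{vf}(2) and \eqref{hb},
$$
|\theta|\binom njw_n[Dh^\be]_7\lesssim c(j)\Lambda w_{n-j}.
$$
So \eqref{pair} shows that $\CR_\al$ contributes $C\sum_jc(j)M_{n-j}$.

For $\CT_\al$, write $D=(D+t\na_x)-t\na_x$. Then $Df_{\al-\be}$ is a combination of derivatives of order $n-j+1$ with coefficients at most $\br t$. By \eqref{w1}, $n\lesssim\br t^2\sqrt{\ga_n\ga_{n-j+1}}$. The second inequality of \eqref{w2} now shows that $\CT_\al$ contributes
\begin{equation}\label{trans}
C_\la\sum_{1\leq j\leq n/2}p_j\sup_t\Big\{\br t^3\max_{|\be|=j}\|E_\be\|_{L^\infty}\Big\}\,y_{n-j+1}.
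\end{equation}
By \eqref{low}, the sum of these numbers over $n$ is $o(1)Y_T$.
\end{proof}

\section{Estimate on macroscopic dissipation}

We first control the norm $\|\cdot\|_\fp$, and then the density.

\begin{lemma}\label{kato}
For $\psi=w_nf_\al$ it holds that $\|\psi\|_{L^2_T(\fp)}^2\lesssim\|\psi\|_{X_n}^2+\Sigma_n\|\psi\|_{X_n^+}$.
\end{lemma}

\begin{proof}
Consider the Fourier multiplier
$$
\fs(t,k,\xi)=\sum_{k'\neq k}\br{k'}^{-6}\int_0^t\br{\xi+tk-\tau(k-k')}^{-4}d\tau .
$$
It is bounded and satisfies $(\pa_t-k\cdot\na_\xi)\fs=\fp$. Since $|\xi|\leq|\xi+tk-\tau(k-k')|+t(|k|+|k'|)$, we also have
$$
|\xi|\fs\lesssim\sum_{k'\neq k}\br{k'}^{-6}\frac{1+t(|k|+|k'|)}{|k-k'|}\lesssim\br t .
$$
The symmetric operator $\FM=\omega\,\fs\,\omega$ is thus bounded on $L^2$, and $\|D^*\FM\psi\|\lesssim\br t\|\psi\|$. Moreover $\|\FM\psi\|_\si\lesssim\|\omega\psi\|_{L^2_xH^1_v}\lesssim\|\psi\|_\si$. Multiplication by $\omega^2$ is convolution with $Ce^{-|\xi|}$, and $\fp(\xi)\lesssim\fp(\xi')\br{\xi-\xi'}^4$. Hence $\|\FM\psi\|_\fp\lesssim\|\psi\|_\fp$, and $\FM$ is bounded on $X_n^+$. Now
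$$
\frac d{dt}(\FM\psi,\psi)=\|\psi\|_\fp^2+2\big((\pa_t+v\cdot\na_x)\psi,\FM\psi\big).
$$
By \eqref{block} and \eqref{coef}, the last term is bounded in absolute value by a constant times
$$
\Big(\ga_n+\br t\|E\|_{L^\infty}+\nu\sup_x|f|_\si^2\Big)\|\psi\|^2+\nu\|\psi\|_\si^2+|(w_nS_\al,\FM\psi)| .
$$
We integrate in time and apply \eqref{close}, \eqref{finite} and Lemma \ref{src}.
\end{proof}

\begin{lemma}\label{dens}
It holds that $\CM_T\lesssim1+\eta(Y_T+\CM_T)$.
\end{lemma}

\begin{proof}
\underline{\it Reduction to $\Omega_n$.} The sum $\CM_T$ is finite because $M_n\lesssim\br T^{3/2}y_n$. By \eqref{close} and Lemma \ref{vf}(3), $\sum_{n<40}M_n\lesssim\eta$. For a function $I(t,k)$ put
$$
\|I\|_{(n)}^2=\sum_k\int_0^T\mathbf 1_{\Omega_n}\Lambda^2w_n^2|k|^{-2}|I|^2dt .
$$
The sum of $|\hat\rho_{\al+\be}|^2$ over the six indices with $|\be|=1$ is at least $\frac12|k|^2\br t^2|\hat\rho_\al|^2$. Outside $\Omega_n$ we have $w_n\leq\frac17|k|\br tw_{n+1}$ by \eqref{w1}. As $\sqrt{12}/7<1/2$, it follows that
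$$
M_n\leq\tfrac12M_{n+1}+\max_{|\al|=n}\|\hat\rho_\al\|_{(n)} .
$$
It therefore suffices to bound the sum over $n\geq40$ of the last term.

\medskip
\noindent\underline{\it Damped plane waves.} Let $0\leq\tau\leq t$, $k\neq0$, $r=t-\tau$ and $\fr=\nu|k|^2r^3$. We call $a(t,\tau,k,v)$ an amplitude if each of its derivatives in $v$, of order zero included, is bounded by $(1+\fr)^{-1}$ times a fixed polynomial in $v$. Put
$$
J_ah=\int a\,e^{-irk\cdot v}\,\sm\,\hat h(\tau,k,v)\,dv .
$$
The functions $(1+\fr)a\mu^{1/4}$ are bounded in the Schwartz class, so that
$$
(1+\fr)|J_ah|\lesssim\int\br{\xi-rk}^{-10}|\widetilde{\mu^{1/4}h}(\tau,k,\xi)|\,d\xi .
$$
By the Cauchy-Schwarz inequality, for $i=0,1,2$,
\begin{equation}\label{trace}
\sum_{k\neq0}\int_\tau^\infty|k|\br{rk}^{-2i}(1+\fr)^2|J_ah|^2dt\lesssim\|h(\tau)\|_{-i}^2 .
\end{equation}
Integration by parts shows that $J_a(D_ih)=\br{rk}J_{a'}h$ for another amplitude $a'$.

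Let $A(\tau,v)=\Phi*G(\nu\tau)$. Its derivatives in $v$ are bounded, and $A\geq c\br v^{-3}I$, by Lemmas \ref{hom} and \ref{coll}(3). Therefore
$$
a=\exp\Big(-\nu\int_\tau^t(t-\tau')^2\,k\cdot A(\tau',v)k\,d\tau'\Big)
$$
is an amplitude, and $|\pa_v^\be(a-1)|\lesssim\fr\br v^{3|\be|}$. With this choice, $J_af_\al=\hat\rho_\al(t,k)$ at $\tau=t$, and
\begin{equation}\label{dJ}
\pa_\tau J_af_\al=J_a(\pa_\tau+v\cdot\na_x)f_\al+\nu r^2J_{(k\cdot Ak)a}f_\al .
\end{equation}
Write $H=\sm f_\al$. The collision term is $Z^\al\Ga(u,u)=\Ga(u_G,f_\al)+\Ga(f_\al,u_G)+\mathcal C_\al$, where
\begin{gather*}
\mathcal C_\al=\Ga(f-g,f_\al)+\Ga(f_\al,f-g)+\CN_\al,\\
\sm\{\Ga(u_G,f_\al)+\Ga(f_\al,u_G)\}=A:\na_v^2H+(\Phi*H):\na_v^2G+16\pi GH .
\end{gather*}
With summation over repeated indices,
$$
aA_{il}\pa_i\pa_lH=\pa_i\pa_l(aA_{il}H)-2\pa_i(aA_{il})\pa_lH-\pa_i\pa_l(aA_{il})H .
$$
After integration against $\nu e^{-irk\cdot v}$, the first term on the right cancels the last term of \eqref{dJ} exactly. Integrating \eqref{dJ} over $0\leq\tau\leq t$, we arrive at
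\begin{equation}\label{volt}
\hat\rho_\al(t,k)+\int_0^tV(t,\tau,k)\hat\rho_\al(\tau,k)\,d\tau=I:=I_0+I_1+I_2+I_3 .
\end{equation}
Here $V=-i\theta|k|^{-2}\int a\,e^{-irk\cdot v}\,k\cdot\na_vG(\nu\tau)\,dv$, and
\begin{gather*}
I_0=J_af_\al|_{\tau=0},\qquad I_1=-\int_0^tJ_a(E\cdot Df_\al+\CT_\al)\,d\tau,\qquad I_2=-\int_0^tJ_a\CR_\al\,d\tau,\\
I_3=\nu\int_0^tJ_a\mathcal C_\al\,d\tau+\nu\sum_W\int_0^tJ_{a_W}W\,d\tau .
\end{gather*}
In the last sum the $a_W$ are amplitudes, and $W$ runs over $f_\al$, the $D_if_\al$, and $\sm^{-1}(\Phi*H):\na_v^2G$. Each of these satisfies
\begin{equation}\label{W}
\|W\|_{0}\lesssim\|f_\al\|_\si,\qquad\|W\|_{-2}\lesssim\|f_\al\| .
\end{equation}

\medskip
\noindent\underline{\it The Volterra equation.} Let $V_s(r,k)=\theta_0r\widetilde G(s,rk)$. By the bound on $a-1$, \eqref{data} and Lemma \ref{hom}, for $\tau\leq t'\leq t$,
$$
|V(t',\tau,k)-V_{\nu t}(t'-\tau,k)|\lesssim\eps\br{t-t'}\br{t'-\tau}^{-4}.
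$$
Fix $t$ and regard \eqref{volt} on $[0,t]$ as a convolution equation with kernel $V_{\nu t}$, with the error moved to the right. Lemma \ref{res} gives
$$
|\hat\rho_\al(t,k)|\lesssim|I(t,k)|+\int_0^t\br r^{-4}\big(|I(\tau,k)|+\eps|\hat\rho_\al(\tau,k)|\big)d\tau .
$$
Since $\Lambda/\br t$ and $\ga_n$ are nonincreasing,
\begin{equation}\label{ratio}
\frac{(\Lambda w_n)(t)}{(\Lambda w_n)(\tau)}\leq\frac{\br t}{\br\tau}e^{-\ga_n(t)r}\leq\br r .
\end{equation}
Also, $(t,k)\in\Omega_n$ implies $(\tau,k)\in\Omega_n$. For small $\eps$, Young's inequality therefore yields $\|\hat\rho_\al\|_{(n)}\lesssim\|I\|_{(n)}$.

\medskip
\noindent\underline{\it Estimates on $I_0$ and $I_1$.} On $\Omega_n$ we have $\Lambda\leq C+C_\la\ka\bar n^3\lesssim\bar n^3$. By \eqref{trace}, $\|I_0\|_{(n)}\lesssim\bar n^3w_n(0)[f_0]_n$, and these numbers have sum at most $C$. Next, \eqref{w6} gives $(\Lambda w_n)(t)|k|^{-1}\br{rk}\leq C_\la\br\tau^2w_n(\tau)$ on $\Omega_n$. By Minkowski's inequality and \eqref{trace},
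$$
\|I_1\|_{(n)}\leq C_\la\sum_{|\be|\leq n/2}\binom\al\be\int_0^T\br\tau^2w_n\|E_\be\|_{L^\infty}\|f_{\al-\be}\|\,d\tau .
$$
By \eqref{w2} and \eqref{low}, the total contribution of $I_1$ is $o(1)Y_T$.

\medskip
\noindent\underline{\it Estimates on $I_2$.} This term contains the plasma echoes, and we treat it by Schur's test as in \cite{BMM}. Let $\Xi=(1+|k-l|)(1+|tk-\tau l|)$. Note that $rk=(tk-\tau l)-\tau(k-l)$. Integration by parts in $v$ gives, for any amplitude $a'$,
$$
\Big|\int a'e^{-irk\cdot v}\sm\,\hat h(\tau,k-l,v)\,dv\Big|\lesssim\Xi^{-8}[h]_{16}.
$$
By \eqref{hb} and \eqref{ratio}, $(\Lambda w_n)(t)|k|^{-1}|I_2|$ is then bounded by a constant times
$$
\sum_{\be\leq\al}\frac{\binom\al\be}{\binom nj}c(j)\sum_{l\neq0}\int_0^t(\mathbf 1_{l=k}+\ka\mathbf 1_{l\neq k})\,\mathcal K\,\frac{(\Lambda w_{n-j})(\tau)}{|l|}|\hat\rho_{\al-\be}(\tau,l)|\,d\tau,
$$
where
$$
\mathcal K=\frac{\br t}{\br\tau}\,\frac{1+r|k|}{|k|}\,e^{-\ga_n(t)r}\,\Xi^{-8}.
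$$
We always have $1+r|k|\leq\Xi\br\tau$ and $\br t\leq2\Xi\br\tau$. If $l=k$, then $1+r|k|=\Xi$. So $\mathcal K\lesssim\Xi^{-5}$ if $l=k$ or $\tau\leq2\Xi$. In the remaining case $r|k|\geq\tau-\Xi\geq\tau/2$, whence $r\geq\br t/(6|k|)$. Then \eqref{w5} gives $\mathcal K\leq C_\la|k|\Xi^{-5}$ on $\Omega_n$. The kernel $|k|\Xi^{-5}$ satisfies
$$
\sum_k\int|k|\Xi^{-5}dt\lesssim1,\qquad\sum_{l\neq0}\int|k|\Xi^{-5}d\tau\lesssim\sum_{l\neq0}\frac{|k|}{|l|}\br{k-l}^{-5}\lesssim1 .
$$
Hence $\|I_2\|_{(n)}\lesssim(1+C_\la\ka)\sum_jc(j)M_{n-j}$, and the total contribution of $I_2$ is $O(\eta\CM_T)$.

\medskip
\noindent\underline{\it Estimates on $I_3$.} We claim that for any amplitude $a'$ and any $h$,
\begin{multline}\label{I3}
\Big\|\nu\int_0^tJ_{a'}h\,d\tau\Big\|_{(n)}\lesssim|\theta|\min\Big\{\nu^{5/6}\|w_nh\|_{L^2_T(0)},\ \nu^{1/2}\|w_nh\|_{L^2_T(-1)}\Big\}\\
+C_\la\ka\|\sqrt{\ga_n}w_nh\|_{L^2_T(-2)} .
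\end{multline}
For the part $|\theta|$ of $\Lambda$, we use the Cauchy-Schwarz inequality in $\tau$, the bound \eqref{trace} with $i=0$ or $1$, and
$$
\int_0^\infty\frac{dr}{(1+\fr)^2}\lesssim\nu^{-1/3},\qquad\int_0^\infty\frac{\br{rk}^2dr}{(1+\fr)^2}\lesssim\nu^{-1}.
$$
For the other part put $\ga=\ga_n(t)$. Since $w_n(t)\leq e^{-\ga r}w_n(\tau)$ and $\ga\leq\ga_n(\tau)$, the same inequality gives
$$
\frac{w_n(t)}{|k|}\int_0^t|J_{a'}h|\,d\tau\lesssim\frac{\ga^{-1}+|k|^2\ga^{-3}}{|k|^{3/2}}\Big(\int_0^t(\ga_nw_n^2)(\tau)|k|\br{rk}^{-4}|J_{a'}h|^2d\tau\Big)^{1/2}.
$$
By \eqref{w4} the fraction on the right is at most $C_\la\br t^2$ on $\Omega_n$. As $\nu\br t^3d(t)\leq1$, the bound \eqref{trace} with $i=2$ completes the proof of \eqref{I3}.

By \eqref{W} and \eqref{I3}, the terms $W$ contribute $O((\nu^{1/3}+C_\la\ka)y_n)$. By Lemma \ref{tri}, the total contribution of $\CN_\al$ is $O(\eta Y_T)$. For $h=\mathcal C_\al-\CN_\al$, Lemma \ref{coll} gives $\|h\|_{-2}\leq C_\la\|f_\al\|$ and
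$$
|\theta|\,\|h\|_{\si'}\lesssim\big([\bar f-g]_2+[\theta f_{\neq}]_2\big)\|f_\al\|_\si+\br t[\theta f_{\neq}]_3\|f_\al\| .
$$
In view of \eqref{close}, \eqref{low} and $\nu\int\br t^2d^2dt\lesssim1$, this term contributes $O(\eta y_n)$. Summing over $n\geq40$, we obtain the lemma.
\end{proof}

\section{Global a priori estimate}

\begin{lemma}\label{apr}
There is $C_0$, independent of $K$, such that \eqref{H} implies $Y_T\leq C_0$, provided that $\la$, $\ka$ and $\eps$ are successively chosen small enough.
\end{lemma}

\begin{proof}
Let $n\geq40$ and $\psi=w_nf_\al$. Following Guo \cite{Guo12}, we test \eqref{block} with $w_ne^\phi\psi$. Since $E=-\na_x\phi$, we have $((v\cdot\na_x+E\cdot D)\psi,e^\phi\psi)=0$. By \eqref{cons} and \eqref{pair}, $\|\FP\psi\|\lesssim\|\psi\|_\fp$. Thus \eqref{coer} gives
\begin{multline}\label{energy}
\frac d{dt}(e^\phi\psi,\psi)+c\ga_n\|\psi\|^2+c\nu\|\psi\|_\si^2\\
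\leq C\Big(\fb+\|\pa_t\phi\|_{L^\infty}+\nu\sup_x|f|_\si^2\Big)\|\psi\|^2+C\nu\|\psi\|_\fp^2+2|(w_nS_\al,e^\phi\psi)| .
\end{multline}
The first bracket on the right has integral at most $C$, by Lemmas \ref{aver} and \ref{fin}. Since $\|(e^\phi-1)\psi\|_\fp\lesssim\|\phi\|_{L^\infty}\|\psi\|$, we have $\|e^\phi\psi\|_{X_n^+}\lesssim\|\psi\|_{X_n^+}$. Gronwall's inequality and Lemma \ref{src} yield
$$
\|\psi\|_{X_n}^2\lesssim\|\psi(0)\|^2+\nu\|\psi\|_{L^2_T(\fp)}^2+\Sigma_n\|\psi\|_{X_n^+}.
$$
We combine this with Lemma \ref{kato}, use that $\nu$ is small, and take the square root. The result is $y_n\lesssim w_n(0)[f_0]_n+\Sigma_n$. Summing over $n\geq40$ and adding \eqref{finite}, we get
$$
Y_T\lesssim1+\CM_T+\eta Y_T .
$$
With Lemma \ref{dens} this gives $Y_T+\CM_T\leq C+C\eta(Y_T+\CM_T)$, where $C$ does not depend on $K,\la,\ka$. It remains to make $C\eta\leq1/2$.
\end{proof}

\section{Local existence}

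In the next lemma $\nu>0$ is fixed, and the constants may depend on it.

\begin{lemma}\label{loc}
Let $u(T)\in\CS$ be nonnegative, with $\int\sm u(T)\chi_i\,dv\geq2c_0>0$ for all $x$ and $i$. Then \eqref{feq} has a unique solution $u\in C([T,T+\delta];\CS)$. It is nonnegative, and it satisfies the same lower bounds with $c_0$. Here $\delta>0$ depends only on $\nu,\theta,c_0$ and on upper bounds for $T$ and $[u(T)]_4$.
\end{lemma}

\begin{proof}
Start with $u^0\equiv u(T)$, and let $u^{m+1}$ solve
$$
(\pa_t+v\cdot\na_x+E^m\cdot D)u^{m+1}=\nu\Ga(u^m,u^{m+1}),\qquad u^{m+1}(T)=u(T),
$$
where $E^m=-\na_x\phi^m$ is the field of $\sm u^m$. Assume that $u^m\geq0$, $[u^m]_4\leq R$ and $\int\sm u^m\chi_i\,dv\geq c_0$ on $[T,T+\delta]$, with $\delta\leq1$. Then $\pa_t\phi^m$ is bounded in terms of $R$, by the continuity equation.

Apply $Z^\al$ and test with $e^{\phi^m}u^{m+1}_\al$. The leading collision term is handled by Lemma \ref{coll}(3). In the other terms we put one factor in $L^\infty_x$ and use Lemma \ref{vf}(2). The collision terms, measured in $\|\cdot\|_{\si'}$, and the field terms, measured in $L^2$, are then bounded by $C[u^m]_4[u^{m+1}]_4$ if $n=4$. If $n\geq5$, they are bounded by
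$$
C_n\big([u^m]_{n-1}[u^{m+1}]_n+[u^m]_n[u^{m+1}]_{n-1}\big).
$$
These estimates are unaffected, uniformly in $0<\varsigma\leq1$, if $\varsigma\sum_iZ_i^*Z_i$ is added to the operator on the left. The equation is then a linear parabolic one, and letting $\varsigma\to0$ produces $u^{m+1}\in C([T,T+\delta];\CS)$.

For $n=4$, Gronwall's inequality gives $[u^{m+1}]_4\leq R$, if $R$ is large in terms of the datum and $\delta$ is then small. The lower bounds persist for small $\delta$, because the time derivatives of the moments are bounded by Lemma \ref{coll}(2). Since $Q(F,H)=(\Phi*F):\na_v^2H+8\pi FH$, the maximum principle gives $u^{m+1}\geq0$. For $n\geq5$ the estimates are linear in the norms of order $n$. By induction on $n$, these norms are bounded uniformly in $m$ on the same interval. Finally, the same computation for differences gives
$$
\|(u^{m+1}-u^m)(t)\|^2\leq C\int_T^t\|u^m-u^{m-1}\|^2d\tau .
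$$
The sequence thus converges in $L^2$, and in $\CS$ by interpolation. The difference estimate also proves uniqueness.
\end{proof}

\begin{lemma}\label{ext}
Assume \eqref{H}, with $\la$ and then $\eps$ small enough. The solution extends to some interval $[0,T+\delta]$ with $Y_{T+\delta}<\infty$, and $T'\mapsto Y_{T'}$ is continuous on that interval.
\end{lemma}

\begin{proof}
By \eqref{coef} and Lemma \ref{loc}, the solution extends in $\CS$. For $N\geq80$, let $Y^N$ be the sum of the $y_n$ over $n\leq N$, computed on $[T,T+\delta]$ in place of $[0,T]$. It is continuous in $\delta$, and it is at most $K$ for $\delta=0$. All restrictions on $\delta$ below may depend on the solution, but not on $N$.

The blocks $n<40$ contribute at most $2K$ for small $\delta$. For $40\leq n\leq N$ we repeat \eqref{energy}, with Lemma \ref{coll}(3) in place of \eqref{coer}. The term $\|\psi\|_\fp^2$ is then absent, and the coefficient of $\|\psi\|^2$ has integral at most $1$ for small $\delta$. We estimate $E_\al\cdot Du_G+\CR_\al$ directly in $L^1_tL^2$, the term $\CN_\al$ as in Lemma \ref{tri}, and $\CT_\al$ by \eqref{trans}. Only blocks of order at most $N$ occur, and we obtain
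$$
Y^N\leq C_1K+\big\{C\la+C_\la\delta\br{T+\delta}\big\}(1+Y^N)Y^N+C_\la Y^N\sum_{1\leq j\leq N/2}e_j .
$$
Here $C_1\geq1$ does not depend on $K$ or $\la$, and $e_j$ is the supremum of $p_j\br t^3\max_{|\be|=j}\|E_\be\|_{L^\infty}$ over $[T,T+\delta]$.

Suppose $Y^N\leq2C_1K$. Then $e_j\leq C_\la2^{-j}$, so the sum over $j>J$ is as small as we wish for some $J=J(\la)$. The sum over $j\leq J$ is continuous in $\delta$, and at $\delta=0$ it is $o(1)$ by \eqref{low}. If $K\la$, $\eps$ and $\delta$ are small, it follows that $Y^N\leq C_1K+Y^N/4$. By continuity in $\delta$, we get $Y^N\leq2C_1K$ for all $N$ on a common interval. Hence $Y_{T+\delta}<\infty$. Each $y_n$ is continuous and nondecreasing in $T'$, so dominated convergence gives the last assertion.
\end{proof}

\section{Proof of global existence}

\begin{proof}[Proof of Theorem \ref{main}]
If $F$ solves \eqref{VPL}, then so does
$$
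aF(t/\ell,\,x+Ut/\ell,\,U+\ell v),
$$
with $(\theta,\nu)$ replaced by $(\theta\ell/a,\nu/(a\ell))$. As the left side of \eqref{small} tends to zero, the conserved quantities of $F_0$ tend to those of $\mu$. We can therefore achieve $M=\mu$ with parameters $(a,\ell,U)$ that tend to $(1,1,0)$. Since $q>1/4$, the new datum satisfies the first line of \eqref{data} with a larger $B$. Such data $f_0$ form a precompact set in $L^2$. So the $L^1$ smallness in \eqref{small} gives the second line of \eqref{data}, with $\eps$ as small as we wish.

Take $K\geq\max(1,2C_0)$ such that $Y_0\leq K$ for all $\la\leq1/(2B)$. Then fix $\la,\ka,\eps$ as required by Lemmas \ref{apr} and \ref{ext}. Let $T^*$ be the supremum of all $T$ for which a solution satisfying \eqref{H} exists, and suppose $T^*<\infty$. By \eqref{gev} and the equation, the solution extends to $T^*$, and \eqref{H} holds there. Lemma \ref{apr} gives $Y_{T^*}\leq K/2$. By Lemma \ref{ext}, \eqref{H} then holds beyond $T^*$, a contradiction. The solution is thus global, and it is unique by Lemma \ref{loc}.

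From here on we drop the subscript $\la$. The bounds \eqref{res1} follow from \eqref{gev} and \eqref{damp}. The first bound in \eqref{res2} follows from \eqref{ed}, interpolation and Lemma \ref{vf}(2). For the second one, let $\nu t\geq s_0$, so that $\fb=0$ in \eqref{coer}. Then
$$
\frac d{dt}\|f\|^2+c\nu\|f\|_\si^2\lesssim\nu\|\FP f\|^2+\br t\|E\|\lesssim\nu e^{-c(\nu t)^{1/9}}+e^{-ct^{1/3}} .
$$
Fix $t_1$ with $\Upsilon=\nu t_1\geq2s_0$, and let $R=\Upsilon^{1/9}$. The inequalities \eqref{logint} hold also for $h=f$. They give $\nu\|f\|_\si^2\geq c\Upsilon^{2/3}t_1^{-1}\|f\|^2$ whenever $\|f\|\geq e^{-R}$. Integrating over $[t_1/2,t_1]$ as in Lemma \ref{enh}, we get $\|f(t_1)\|\leq Ce^{-cR}$, and we interpolate again. The convergence of $\bar F$ follows from \eqref{close}. It is not affected by the change of variables, because $G$ is continuous from $[0,\infty]$ into the Schwartz class.
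\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
For the first corollary take $\theta_0=0$ and $G_0=\bar F_0$. Note that $\delta F$ solves \eqref{VPL} with parameters $(\theta,\nu)$ exactly when $F$ solves it with $(\delta\theta,\delta\nu)$.

For the second, $G(s)$ is positive and, by uniqueness, radial for all $s\in[0,\infty]$. Its one-dimensional marginal has derivative $-2\pi zG(s,|z|)$ at $z$, so its only critical point is a maximum at zero. Penrose's criterion \cite{Pe} (see also \cite[Section 2]{MV}) then gives \eqref{Pen} for every $\theta_0>0$.
\end{proof}

\section{Appendix}

We use the following known facts for a nonnegative datum $G_0$ that is bounded by a Gaussian and has the moments of $\mu$. By \cite[Theorem 1.2]{GS}, the homogeneous Landau-Coulomb equation has a global smooth solution. For positive times it is strictly positive and lies in the Schwartz class, and its Fisher information is nonincreasing. Bounded solutions of finite energy are unique \cite{Fo}. By \cite{CDH}, every polynomial moment of $G$ grows at most linearly in $s$, and the relative entropy of $G(s)$ with respect to $\mu$ decays faster than any power of $s$.

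\begin{lemma}\label{hom}
Write $G(s)=\mu+\sm g(s)$ in the slow time $s$. Then $g$ and $\pa_sg$ are bounded in $\CS$, and $g(s)\to0$ in $\CS$ as $s\to\infty$. Moreover $\int G\chi_i\,dv\geq c$ for all $s$ and $i$. There is $s_0\geq1$ such that $|g(s)|_\Ga\leq c_1$ for $s\geq s_0$ and
\begin{equation}\label{coerG}
(L_{\sm+g(s)}h,h)\geq c|h|_\si^2-C|\FP h|_2^2-C\mathbf 1_{s\leq s_0}|h|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{loc} and uniqueness, $g$ is continuous with values in $\CS$ on some maximal interval. The Fisher information bounds $|G|_{L^3}$ for $s\geq1$. By the Csisz\'ar-Kullback inequality and the moment bounds, $|\br v^{32}(G-\mu)|_{L^1}\to0$. H\"older's inequality then gives $|\br v^8(G-\mu)|_2\to0$. By Lemma \ref{coll}(1), this provides $s_0$. The moments $\int G\chi_i\,dv$ are positive and continuous on $[0,\infty]$, hence bounded below. Now \eqref{coerG} follows from Lemma \ref{coll}(3) and (4).

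We have $\FP g_\al=0$ for all $\al$. On the maximal interval, for $|\al|=n$ and with $[g]_{-1}=0$,
$$
\frac d{ds}|g_\al|_2^2+c|g_\al|_\si^2\leq C\mathbf 1_{s\leq s_0}|g_\al|_2^2+C_n\big(1+[g]_{n-1}^2+|g_\al|_2^2\big)\sum_{|\be|<n}|g_\be|_\si^2 .
$$
By induction on $n$, $\sup_s|g_\al|_2^2+\int|g_\al|_\si^2ds<\infty$. By Lemma \ref{loc} the interval is $[0,\infty)$. So $g$ is bounded in $\CS$, and by the equation so is $\pa_sg$. A bounded family in $\CS$ that tends to zero locally in $L^2$ tends to zero in $\CS$.
\end{proof}

The last lemma is a standard resolvent bound, cf.~\cite{GNR,IPWW}.

\begin{lemma}\label{res}
Assume \eqref{Pen}. For $s\in[0,\infty]$ and $k\neq0$, the solution of $z+V_s(\cdot,k)*z=I$ on the half line is $z=I+W_s(\cdot,k)*I$, where $|W_s(r,k)|\leq C\br r^{-5}$.
\end{lemma}

\begin{proof}
Let $\mathcal L(\zeta)$ be the Laplace transform of $V_s(\cdot,k)$. Rescaling $r$ by $|k|$ and integrating by parts twice, we find $|\pa_\zeta^m\mathcal L|\lesssim(|k|+|\zeta|)^{-2}$ for ${\rm Re}\,\zeta\geq0$ and $m\leq5$. By \eqref{Pen} and compactness, $|1+\mathcal L|\geq c$. So $-\mathcal L/(1+\mathcal L)$ is holomorphic in the right half plane, and it is $O((1+|\zeta|)^{-2})$ together with five derivatives. Its inverse Laplace transform is the required kernel.
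\end{proof}

\end{document}
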